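\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\title{Bergman kernels and the regularity of the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the expansion of the Bergman kernel of the $N$-th power
of a positive line bundle depends on the regularity of the metric. For an
arbitrary smooth metric and at every order, we bound the remainder, on and
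off the diagonal, in terms of the derivatives of the metric. We prove a
matching lower bound, valid for each metric. In particular, the expansion
holds on the diagonal with factorial coefficients and an error $O(e^{-cN})$
if and only if the metric is real-analytic.

We also show that the Bergman kernel obeys the sharp Gaussian upper bound
if and only if the metric is real-analytic. On the other hand, Zelditch's
conjecture that exponential decay off the diagonal already forces
analyticity is false.
\end{abstract}

\section{Introduction}

The Bergman kernel $S_N$ of the $N$-th power of a positive line bundle has
an expansion in decreasing powers of $N$. Deleporte \cite[Theorem 1]{De}
and Rouby, Sj\"ostrand and V\~u Ng\d{o}c \cite{RSV} proved that, for a
real-analytic metric, the $k$-th coefficient is $O(R^kk!)$ and the
expansion can be summed with an error $O(e^{-cN})$. In this paper we remove
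the analyticity hypothesis from this theorem, and we prove its converse.

We give a bound for the remainder at every order and for every smooth
metric (Theorem \ref{thr:exp}). It contains the analytic case and the
Gevrey case of \cite{XX}, and it gives the asymptotics conjectured by
Hezari and Xu \cite{HX1} in Denjoy--Carleman classes. We then show that
this bound is optimal for \emph{each} metric (Theorem \ref{thr:sharp}).
This leads to two characterisations of real-analytic metrics by their
Bergman kernels (Theorem \ref{thr:anal}). The second one is a corrected
form of a conjecture of Zelditch, whose original form we disprove (Theorem
\ref{thr:counter}).

\subsection{Bergman kernels and growth sequences}

Let $M$ be a compact connected complex manifold of dimension $d\geq1$, and
let $(L,h)$ be a holomorphic line bundle over $M$ with a smooth, positively
curved metric. We fix finitely many charts, defined near the closed ball of
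radius $2$ in $\C^d$, whose unit balls cover $M$. On each of them we fix a
holomorphic frame of $L$, with squared norm $e^{-\varphi}$. The K\"ahler
form is $\omega=\frac{i}{2\pi}\partial\overline\partial\varphi$, the volume
form is $\omega^d/d!=\pi^{-d}\det(\varphi_{j\bar k})\,\dd z$, and $\dist$
is the distance of the metric $\sum\varphi_{j\bar k}\dd z_j\dd\bar z_k$.

Let $S_N$ be the orthogonal projector from $L^2(M,L^{\otimes N})$ onto
$H^0(M,L^{\otimes N})$. In a frame, its kernel is a holomorphic function
$K_N(x,\bar y)$, and we write
\[
 |S_N(x,y)|=|K_N(x,\bar y)|\,e^{-N(\varphi(x)+\varphi(y))/2},
 \qquad \Pi_N(x)=N^{-d}|S_N(x,x)|.
\]
The letters $C,c$ denote positive constants which may change from line to
line. They may depend on $(L,h)$ and on the charts, but never on $N$ or on
the order of an expansion or of a derivative.

We use three standard facts; see \cite{BBS,MM} for the first two and
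\cite{Ca,Ze} for the third.

\begin{prop}\label{prop:known}\leavevmode
\begin{enumerate}
\item If a section $f$ of $L^{\otimes N}$ is holomorphic on the ball $V$ of
centre $x$ and radius $cN^{-1/2}$, then
$|f(x)|_h\leq CN^{d/2}\|f\|_{L^2(V)}$. In particular $|S_N(x,y)|\leq CN^d$.
\item For $N$ large and every smooth section $u$, one has
$\|u-S_Nu\|\leq CN^{-1/2}\|\overline\partial u\|$.
\item There are smooth real functions $a_0=1,a_1,\ldots$ on $M$ such that,
for every $k\geq1$,
\[
 E_k:=\sup_{N\geq1}\,\sup_M\,N^k\Big|\Pi_N-\sum_{j<k}N^{-j}a_j\Big|<\infty.
\]
\end{enumerate}
\end{prop}

Thus $E_k$ is the best constant in the $k$-th remainder. Letting
$N\to\infty$ gives $|a_k|\leq E_k$. For a function $f$ in a chart we let
\[
 |\nabla^mf(y)|=\sup_{|v|=1}\Big|\frac{\dd^m}{\dd s^m}f(y+sv)\big|_{s=0}\Big|,
 \qquad
 T_mf(y,z)=\sum_{|\alpha|\leq m}\frac{\partial_z^\alpha f(y)}{\alpha!}z^\alpha,
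\]
where $s$ is real and only holomorphic derivatives appear in $T_m$.

\begin{defn}
The \emph{growth sequences} of the metric and of the Bergman kernel are
\[
 A_n=\max\Big(1,\ \max_{1\leq j\leq n}\ \sup_{|y|\leq1}
   \Big(\frac{|\nabla^{j+2}\varphi(y)|}{(j+2)!}\Big)^{1/j}\Big),
 \qquad
 B_k=\max\Big(1,\ \max_{1\leq j\leq k}\Big(\frac{E_j}{j!}\Big)^{1/(2j)}\Big),
\]
where the supremum also runs over the charts.
\end{defn}

Both sequences are non-decreasing. The metric is real-analytic exactly when
$A_n$ is bounded, and $s$-Gevrey exactly when $A_n=O(n^{s-1})$.

\subsection{Statement of the main results}

A smooth potential has no holomorphic extension, so we state the expansion
with Taylor polynomials.

\begin{theorem}\label{thr:exp}
There exist $C,c>0$ such that the following holds for all $n,N\geq1$, with
\[
 \mathcal R_{n,N}=N^d\Big(\frac{CnA_n^2}{N}\Big)^{n/2}.
\]
\begin{enumerate}
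\item In each chart, for $|y|\leq1$ and $x=y+z$ with $|z|\leq c/A_n$,
\[
 \Big|K_N(x,\bar y)-e^{NT_{n+1}\varphi(y,z)}
   \sum_{2j<n}N^{d-j}\,T_{n-1-2j}a_j(y,z)\Big|
 \leq\mathcal R_{n,N}\,e^{N(\varphi(x)+\varphi(y))/2}.
\]
\item For all $x,y\in M$, one has
$|S_N(x,y)|\leq CN^de^{-cN\dist(x,y)^2}+\mathcal R_{n,N}$.
\item For $j\geq1$, $m\geq0$ and $|y|\leq1$, one has
$|\nabla^ma_j(y)|\leq j!\,m!\,(CA_{2j+m})^{2j+m}$.
\end{enumerate}
\end{theorem}

If $A_n$ is bounded, taking for $n$ a small multiple of $N$ gives back the
theorem of \cite{De,RSV}. For an $s$-Gevrey metric one obtains the error
$O(e^{-cN^{1/(2s-1)}})$ of \cite{XX}. General Denjoy--Carleman classes,
including the quasi-analytic ones, are treated in Corollary \ref{cor:DC}.

The next result says that no metric does better than Theorem \ref{thr:exp}
predicts, up to one derivative and to the value of $C$.

\begin{theorem}\label{thr:sharp}
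There exist $C,c>0$ such that, for every $k\geq1$,
\[
 cA_{2k-1}\leq B_k\leq CA_{2k}.
\]
\end{theorem}

Hence, for any positive non-decreasing sequence with
$\Lambda_{n+1}=O(\Lambda_n)$, one has $A_n=O(\Lambda_n)$ if and only if
$E_k\leq k!\,(C\Lambda_{2k})^{2k}$ for some $C$ and all $k$. For instance,
the metric is $s$-Gevrey if and only if $E_k\leq C^kk!^{2s-1}$. In the
analytic case, there is also a criterion which involves only the size of
the kernel.

\begin{theorem}\label{thr:anal}
The following properties are equivalent.
\begin{enumerate}
\item[(i)] The metric $h$ is real-analytic.
\item[(ii)] There exist $C,R,c'>0$ and $0<c<1/R$ such that, on $M$ and for
all $k$ and $N$,
\[
 |a_k|\leq CR^kk!,\qquad
 \Big|\Pi_N-\sum_{k\leq cN}N^{-k}a_k\Big|\leq Ce^{-c'N}.
\]
\item[(iii)] There exist $C>0$ and $0<\gamma\leq1$ such that, for all $N$
and all $x,y\in M$,
\[
 |S_N(x,y)|\leq CN^d
 \exp\Big(-\frac N2\dist(x,y)^2+CN\dist(x,y)^{2+\gamma}\Big).
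\]
\end{enumerate}
When they hold, one can take $\gamma=1$.
\end{theorem}

The constant $\frac12$ in (iii) cannot be replaced by an arbitrary positive
constant.

\begin{theorem}\label{thr:counter}
Every positive line bundle over $M$ carries a smooth, positively curved
metric which is not real-analytic and for which
\[
 |S_N(x,y)|\leq CN^de^{-cN\dist(x,y)^2}
 \qquad\text{for all $N\geq1$ and $x,y\in M$.}
\]
\end{theorem}

\subsection{Exponential estimates and regularity}

After \cite{De,RSV}, shorter proofs of the analytic expansion were found by
Charles \cite{Cha}, by Hezari and Xu \cite{HX2}, and by Deleporte, Hitrik
and Sj\"ostrand \cite{DHS}. It was conjectured in \cite{De} that
$s$-Gevrey metrics give coefficients of size $k!^s$ and an error
$O(e^{-cN^{1/s}})$. Xiong and Xu \cite{XX} proved the statement with $2s-1$
in place of $s$, and showed by an example that this exponent cannot be
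lowered. By Theorem \ref{thr:sharp}, the bound $E_k\leq C^kk!^s$ holds
precisely for $\frac{s+1}2$-Gevrey metrics. In general Denjoy--Carleman
classes, Hezari and Xu \cite{HX1} obtained upper bounds for $|S_N|$ and
conjectured the corresponding asymptotics \cite[Conjecture 1.6]{HX1}. To
our knowledge, only the analytic and Gevrey cases were known.

In the converse direction, Zelditch conjectured that the metric must be
real-analytic if, for every $\delta>0$, one has
$|S_N(x,y)|=O(e^{-c(\delta)N})$ on $\{\dist(x,y)\geq\delta\}$. We refer to
\cite[Section 1]{Chr2} for this formulation; see also \cite{Ze2}. Christ
\cite{Chr2} proved the conjecture for weights on $\C^d$ which depend only
on $\Re z$. The metric of Theorem \ref{thr:counter} fails to be analytic at
a single point, which that symmetry excludes. Theorems \ref{thr:sharp} and
\ref{thr:anal} assume no symmetry, and we know of no earlier converse in
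this generality.

Several ingredients of our proofs are borrowed. The replacement of a smooth
potential by its Taylor polynomial on a shrinking ball comes from
\cite{Chr1,HX1}. The recursion for the amplitude and its estimate on nested
domains are due to Charles \cite{Cha}, following Sj\"ostrand; they rest on
the Wick property which is also central in \cite{De}. We include a proof
because we need uniform constants. The passage from a local reproducing
kernel to $S_N$ follows \cite{BBS}. Analyticity is deduced from an absence
of zeros in \cite{Chr2}, for a different holomorphic function. Our main new
tool is Lemma \ref{lem:zero}, in which the potential is recovered as a
simple zero of a linear combination of Bergman kernels of different levels.
This combination approximates a Borel transform of the expansion, closely
related to the logarithmic term of the Szeg\H{o} kernel \cite{LT,EXX}.

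\begin{rem}
We do not know whether the bound on the coefficients in (ii) implies
analyticity without the bound on the remainder. Nor do we know how large
$c$ can be in Theorem \ref{thr:counter}, or whether (iii) along a sparse
sequence of values of $N$ is sufficient.
\end{rem}

\subsection{Outline}

Section \ref{sec:poly} collects elementary facts on polynomial
approximation. In Section \ref{sec:formal} we construct the formal
amplitude of a holomorphic phase. In Section \ref{sec:kernel} we compare it
with the Bergman kernel and prove Theorems \ref{thr:exp} and
\ref{thr:counter}. Section \ref{sec:converse} contains the proofs of
Theorems \ref{thr:sharp} and \ref{thr:anal}.

\section{Polynomial approximation}\label{sec:poly}

In this section we recall how to pass from bounds on a real interval to
bounds on a complex disc, and from approximation rates to bounds on
derivatives.

\begin{lem}\label{lem:bern}\leavevmode
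\begin{enumerate}
\item Let $P$ be a polynomial of degree at most $m$ with $|P|\leq1$ on
$[-\rho,\rho]$. Then $|P(s)|\leq e^{m|s|/\rho}$ for $s\in\C$, and
$|P^{(p)}(0)|/p!\leq(em/(p\rho))^p$ for $p\geq1$.
\item If a homogeneous polynomial $P$ of degree $m$ is bounded by $1$ on
the unit ball of $\R^{2d}$, then $|P(X+iY)|\leq(2e)^m$ for $|X|,|Y|\leq1$.
\item Let $H$ be holomorphic and bounded by $K$ on the unit disc, with
$|H|\leq\eps$ on $[-\rho,\rho]$, where $\rho\leq\frac12$. Then, for every
integer $m\geq1$ and every complex $|s|\leq\rho$,
\[
 |H(s)|\leq e^{m|s|/\rho}(\eps+4K\rho^m).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Bernstein's inequality gives $|P(\rho w)|\leq|w+\sqrt{w^2-1}|^m$ for a
suitable root, and $|w|+\sqrt{1+|w|^2}\leq e^{|w|}$. Cauchy's inequality on
$|s|=p\rho/m$ completes the first point. For the second, apply the first to
$s\mapsto P(X+sY)$. For the third, apply it to the Taylor polynomial of $H$
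of order $m-1$, which is within $2K\rho^m$ of $H$ on $|s|\leq\rho$.
\end{proof}

\begin{lem}\label{lem:sum}
Let $1\leq p\leq m_1\leq m_2\leq\cdots$ be integers and let
$\rho_0\geq\rho_1\geq\cdots>0$, with $m_i^p\rho_i\to0$. Let $f$ be smooth,
and let $P_i$ be polynomials with $|f-P_i|\leq\eps_i$ on
$[-\rho_i,\rho_i]$. If $\deg P_0<p$ and $\deg P_i\leq m_i$ for $i\geq1$,
then
\[
 \frac{|f^{(p)}(0)|}{p!}\leq
 \sum_{i\geq1}\Big(\frac{em_i}{p\rho_i}\Big)^p(\eps_i+\eps_{i-1}).
\]
\end{lem}

\begin{proof}
We may assume that the series converges. Lemma \ref{lem:bern}, applied to
the differences $P_i-P_{i-1}$, shows that its sum bounds every
$|P_i^{(p)}(0)|/p!$. Applied to the difference between $P_i$ and the Taylor
polynomial of $f$ of order $p$, it gives
\[
 \frac{|P_i^{(p)}(0)-f^{(p)}(0)|}{p!}\leq
 \Big(\frac{em_i}{p\rho_i}\Big)^p\big(\eps_i+O(\rho_i^{p+1})\big)
 \longrightarrow0.\qedhere
\]
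\end{proof}

The sequence $A_n$ controls the potentials on the whole of each chart.

\begin{lem}\label{lem:charts}
In each chart, $|\nabla^{j+2}\varphi(x)|\leq(j+2)!\,(CA_j)^j$ for
$|x|\leq2$ and $j\geq1$.
\end{lem}

\begin{proof}
The point $x$ lies in the unit ball of some chart, with potential
$\varphi'$. Near $x$ one has $\varphi=\varphi'\circ\kappa+g$, where the
transition map $\kappa$ and the pluriharmonic function $g$ obey uniform
analytic bounds. To compute $\nabla^{j+2}\varphi(x)$ we may replace
$\varphi'$ by its Taylor polynomial of order $j+2$ at $\kappa(x)$. The
terms of degree at most $2$, together with $g$, contribute at most
$(j+2)!\,C^j$. By Lemma \ref{lem:bern}, the sum of the other terms,
composed with $\kappa$, is holomorphic and bounded by $A_j^{-2}$ on a
complex ball of radius $c/A_j$. We conclude by Cauchy's inequality.
\end{proof}

\section{The formal amplitude}\label{sec:formal}

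In this section $\Phi(z,\zeta)$ is holomorphic near
$\{|z|,|\zeta|\leq2\}\subset\C^d\times\C^d$, and satisfies on this set
\begin{equation}\label{eq:Phi}
 \Phi(z,\zeta)=z\cdot\zeta+O(|(z,\zeta)|^3),\qquad
 \|\partial_z\partial_\zeta\Phi-I\|\leq\delta:=\tfrac1{100}.
\end{equation}
We let $\mu=\det\partial_z\partial_\zeta\Phi$. Constants depend only on $d$.

\subsection{Formal Laplace integrals}

For $|x|,|\eta|<1$ and $|w|,|\theta|\leq1$, write $z=x+w$,
$\zeta=\eta+\theta$ and
\[
 D=\Phi(z,\zeta)-\Phi(z,\eta)-\Phi(x,\zeta)+\Phi(x,\eta)
  =w\cdot\theta+R(x,\eta;w,\theta).
\]
By \eqref{eq:Phi}, $|R|\leq\delta|w||\theta|$ and $R$ vanishes to third
order at the origin. Let $0<r_1,r_2\leq1$, and let $F(z,\zeta)$ be
holomorphic near $\{|w|\leq r_1,|\theta|\leq r_2\}$; it may also depend
holomorphically on $(x,\eta)$. For $l\geq0$ we set
\begin{equation}\label{eq:Il}
 I_l[F](x,\eta)=\frac{(l+d-1)!}{(d-1)!}
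 \Big\langle\frac{(w\cdot\theta)^dF}{D^{l+d}}\Big\rangle,
 \qquad\mathcal I=\sum_{l\geq0}\hbar^lI_l.
\end{equation}
The brackets denote the average over $w=r_1\xi$, $\theta=r_2e^{it}\bar\xi$,
with $\xi$ in the unit sphere of $\C^d$ and $t\in[0,2\pi]$. On this set
$|D|\geq r_1r_2/2$.

Let $I_l^0$ be the same expression with $R=0$. The formula for the moments
of the sphere shows that $I^0_l[w^\alpha\theta^\beta]$ is $\alpha!$ if
$\alpha=\beta$ and $|\alpha|=l$, and is $0$ otherwise. Hence, for a
polynomial $G(w,\theta)$,
\begin{equation}\label{eq:gauss}
 (\pi\hbar)^{-d}\int_{\C^d}G(w,\bar w)e^{-|w|^2/\hbar}\dd w
 =\sum_l\hbar^lI_l^0[G].
\end{equation}
Expanding $D^{-l-d}$ in powers of $R$ gives the convergent series
\begin{equation}\label{eq:series}
 I_l[F]=\sum_{p\geq0}\frac1{p!}I^0_{l+p}[(-R)^pF].
\end{equation}
In particular $I_l[F]$ does not depend on $r_1,r_2$, and makes sense for
germs.

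\begin{lem}\label{lem:I}
One has $I_0[F]=(F/\mu)|_{z=x,\zeta=\eta}$. Moreover, with
$\Theta_i=\partial_{\zeta_i}\Phi(z,\eta)-\partial_{\zeta_i}\Phi(x,\eta)$,
\[
 \mathcal I[\Theta_iF]=\hbar\,\partial_{\eta_i}\mathcal I[F]
   -\hbar\,\mathcal I[\partial_{\eta_i}F],
\]
where $\partial_{\eta_i}F$ is taken with $z,\zeta$ fixed.
\end{lem}

\begin{proof}
Let $H=\partial_z\partial_\zeta\Phi(x,\eta)$. In polar coordinates, the
identity $\pi^{-d}\int e^{-w\cdot H\bar w}\dd w=1/\det H$ reads
$\langle(\xi\cdot H\bar\xi)^{-d}\rangle=1/\det H$. The first claim follows
by letting $r_1,r_2\to0$.

One checks on monomials that $I_l^0[\partial_{\theta_i}G]=I^0_{l+1}[w_iG]$.
With \eqref{eq:series}, this gives
$I_l[\partial_{\zeta_i}F]=I_{l+1}[(\partial_{\theta_i}D)F]$.
Differentiating \eqref{eq:Il} with $w,\theta$ fixed, we obtain
\[
 \partial_{\eta_i}I_l[F]=I_l[\partial_{\eta_i}F]
   +I_{l+1}[(\partial_{\theta_i}D-\partial_{\eta_i}D)F].
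\]
Finally $\partial_{\theta_i}D-\partial_{\eta_i}D=\Theta_i$ and
$I_0[\Theta_iF]=0$.
\end{proof}

\subsection{Construction of the amplitude}

Define $b(x,\eta;\hbar)=\sum_j\hbar^jb_j(x,\eta)$ by the equation
$\mathcal I[\mu(z,\zeta)b(x,\zeta;\hbar)]=1$, that is,
\[
 b_0=1,\qquad
 b_j(x,\eta)=-\sum_{l=1}^jI_l[\mu(z,\zeta)b_{j-l}(x,\zeta)](x,\eta).
\]
This recursion commutes with dilations: for $0<r\leq1$, replacing $\Phi$ by
$r^{-2}\Phi(rz,r\zeta)$ replaces $b_j$ by $r^{2j}b_j(rx,r\eta)$.

\begin{lem}\label{lem:b}
For $j\geq1$ and $|x|,|\eta|<1$, one has
$|b_j(x,\eta)|\leq(Cj/(1-|\eta|))^j$. For every holomorphic germ
$f(z,x,\eta)$ at the origin,
\[
 \mathcal I[\mu(z,\zeta)b(x,\zeta;\hbar)f]=f|_{z=x}.
\]
\end{lem}

\begin{proof}
Taking $r_1=1$ in \eqref{eq:Il} gives, for $l\geq1$,
\[
 |I_l[\mu\,g(\zeta)]|\leq(C_1l/r_2)^l\sup_{|\zeta-\eta|\leq r_2}|g|.
\]
We prove the bound with $C=2C_1$ by induction on $j$. Let
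$\Delta=1-|\eta|$, and choose $r_2=\Delta l/j$ in the $l$-th term of the
recursion. Then $1-|\zeta|\geq\Delta(j-l)/j$, so that
$|b_{j-l}(x,\zeta)|\leq(Cj/\Delta)^{j-l}$. Hence
$|b_j|\leq\sum_{l\geq1}2^{-l}(Cj/\Delta)^j$, as required.

Let $\mathcal E(f)=\mathcal I[\mu bf]-f|_{z=x}$. This vanishes if $f$ does
not depend on $z$, and Lemma \ref{lem:I} gives
\[
 \mathcal E(\Theta_if)=\hbar\,\partial_{\eta_i}\mathcal E(f)
  -\hbar\,\mathcal E(\partial_{\eta_i}f).
\]
As $(\Theta,x,\eta)$ are local coordinates, every germ can be written
$f=f|_{z=x}+\sum_i\Theta_if_i$. By induction on $m$, one has
$\mathcal E(f)=O(\hbar^m)$ for all $f$ and $m$.
\end{proof}

We now express this reproducing property with Gaussian integrals. Fix
$y\in\C^d$ and $\nu>0$. With $z=y+w$, let $q_m(w)$ be the coefficient of
$\lambda^m$ in the formal power series
\begin{equation}\label{eq:Q}
 \exp\big(-\nu\lambda^{-2}R(\lambda y,\lambda\bar y;\lambda w,\lambda\bar w)\big)\,
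 \mu(\lambda z,\lambda\bar z)\,b(\lambda y,\lambda\bar z;\lambda^2/\nu).
\end{equation}
It is a polynomial in $(w,\bar w)$ of degree at most $3m$, and $q_0=1$.

\begin{lem}\label{lem:q}
For $m\geq1$ and every $\alpha$, one has
$\int_{\C^d}w^\alpha q_m(w)e^{-\nu|w|^2}\dd w=0$.
\end{lem}

\begin{proof}
Multiply \eqref{eq:Q} by $(\lambda w)^\alpha$ and integrate each
coefficient against $(\nu/\pi)^de^{-\nu|w|^2}$. By \eqref{eq:gauss}, the
result is the expansion in powers of $\lambda$ of
\[
 \sum_{l,p\geq0}\frac{\hbar^{l-p}}{p!}I_l^0[(-R)^p\mu b\,w^\alpha],
 \qquad\hbar=\lambda^2/\nu,\quad(x,\eta)=(\lambda y,\lambda\bar y).
\]
The terms with $l<p$ vanish since $R=O(|w|)$. By \eqref{eq:series}, the sum
is $\mathcal I[\mu b\,(z-x)^\alpha]$. By Lemma \ref{lem:b}, this is $1$ for
$\alpha=0$ and $0$ otherwise.
\end{proof}

Let $b^{(n)}$ be obtained from $b$ by keeping the terms with $2j<n$, and
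replacing $b_j$ by its Taylor polynomial of order $n-1-2j$ at the origin.
This truncation does not affect $q_0,\ldots,q_{n-1}$. By Lemma \ref{lem:b}
and Cauchy's inequality,
\begin{equation}\label{eq:bn}
 |b^{(n)}(x,\eta;\hbar)-1|\leq\sum_{1\leq j<n/2}(Cn|\hbar|)^j
 \qquad\text{for }|x|,|\eta|\leq\tfrac14.
\end{equation}

\section{Asymptotics of the Bergman kernel}\label{sec:kernel}

In this section we prove a local form of Theorem \ref{thr:exp}. We deduce
from it Theorem \ref{thr:exp}, its Denjoy--Carleman version, and Theorem
\ref{thr:counter}.

\subsection{A local statement}

Fix a point in the closed unit ball of a chart, and translate it to $0$.
Let $[f]_m(z,\zeta)$ be the holomorphic polynomial such that
$[f]_m(z,\bar z)$ is the Taylor polynomial of $f$ of order $m$ at $0$. We
set
\[
 \Phi=[\varphi]_{n+1},\qquad a^{(n)}=\sum_{2j<n}N^{-j}[a_j]_{n-1-2j}.
\]

\begin{prop}\label{prop:local}
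There exist $C,c,c_0>0$, independent of the point, with the following
property. Let $n\geq1$ and $A\geq1$ be such that
$|\nabla^{j+2}\varphi|\leq(j+2)!\,A^j$ on $\{|z|\leq1/A\}$ for
$1\leq j\leq n$. Let $\mathcal R=N^d(CnA^2/N)^{n/2}$.
\begin{enumerate}
\item Suppose that $nA^2\leq c_0N$ and $|x|,|y|\leq c_0/A$. Then
$|a^{(n)}(x,\bar y)-1|\leq\frac12$. If moreover $|y|\leq c_0\sqrt{n/N}$,
then
\begin{equation}\label{eq:local}
 \big|K_N(x,\bar y)-N^de^{N\Phi(x,\bar y)}a^{(n)}(x,\bar y)\big|
 \leq\mathcal R\,e^{N(\varphi(x)+\varphi(y))/2}.
\end{equation}
\item For every $N$, \eqref{eq:local} holds when $y=0$ and $|x|\leq c_0/A$.
Moreover, for all $x\in M$,
\[
 |S_N(x,0)|\leq CN^de^{-cN\dist(x,0)^2}+\mathcal R.
\]
\end{enumerate}
\end{prop}

\begin{proof}\leavevmode
\step{First step: normalisation.}
After a linear change of coordinates, uniformly bounded along with its
inverse, and a change of frame which subtracts from $\varphi$ a
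pluriharmonic polynomial of degree at most $2$, we have
$\varphi=|z|^2+O(|z|^3)$. These operations do not affect the statement. Let
$r=\epsilon/A$. We replace $\varphi$ by $r^{-2}\varphi(rz)$ and set
\[
 \nu=Nr^2,\qquad\varrho=\sqrt{n/\nu}.
\]
The weight is now $e^{-\nu\varphi}$, and
$N^d\omega^d/d!=(\nu/\pi)^dg\,\dd z$ with $g=\det(\varphi_{j\bar k})$. On
the unit ball, $|\nabla^{j+2}\varphi|\leq(j+2)!\,(C\epsilon)^j$ for
$1\leq j\leq n$. Write $P(z)=\Phi(z,\bar z)$. By Lemma \ref{lem:bern} and
Taylor's formula, we can fix $\epsilon$, independently of $n$ and $A$, so
that \eqref{eq:Phi} holds and
\begin{equation}\label{eq:taylor}
 |\varphi-P|(z)\leq\delta|z|^{n+2},\qquad
 \Big|\frac{g(z)}{\mu(z,\bar z)}-1\Big|\leq|z|^n\qquad(|z|\leq1).
\end{equation}
It suffices to prove the estimates with $\mathcal R=N^d(C\varrho)^n$.

Choose $c_1\leq\frac14$ such that the right-hand side of \eqref{eq:bn} is
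at most $\frac12$ when $n|\hbar|\leq c_1^2$, and let $c_2=c_1/4$. Until the
last step we assume that
\[
 |y|\leq\varrho\leq c_2/8,
\]
which follows from the hypotheses of \eqref{eq:local} if $c_0$ is small. We
write $z=y+w$, and note that $\nu|z|^2\leq2n+2\nu|w|^2$.

\step{Second step: expansion of the integrand.}
Let $Q_\lambda(w)$ be \eqref{eq:Q} with $b^{(n)}$ in place of $b$. For
every $w\in\C^d$, it is holomorphic in $\lambda$ and bounded by
$Ce^{\delta\nu|w|^2}$ on the disc $|\lambda|\leq c_1/(\varrho+|w|)$. The
radius of this disc is at least $2$ when $|w|\leq c_2$. Let
\[
 q=\sum_{m<n}q_m,\qquad
 Q^*=Q_1\,e^{-\nu(\varphi-P)(z)}\frac{g(z)}{\mu(z,\bar z)},\qquad
 \Omega(w)=C^n(\varrho+|w|)^ne^{5\delta\nu|w|^2}.
\]
By Cauchy's inequality in $\lambda$, one has $|Q_1-q|\leq\Omega$ for
$|w|\leq c_2$, and $|q|\leq\Omega$ for $|w|\geq c_2/2$. By
\eqref{eq:taylor}, $|Q^*-Q_1|\leq3|z|^ne^{2\delta\nu|z|^2}|Q_1|$. After
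increasing $C$, we therefore have
\begin{equation}\label{eq:Omega}
 |Q^*-q|\leq\Omega\quad\text{for }|w|\leq c_2,\qquad
 |q|\leq\Omega\quad\text{for }|w|\geq c_2/2.
\end{equation}

\step{Third step: the reproducing property.}
Let $\chi(w)\in[0,1]$ be a radial cut-off, equal to $1$ for
$|w|\leq c_2/2$ and supported in $|w|<c_2$. Consider the sections
\[
 u(z)=\chi(w)N^de^{\nu\Phi(z,\bar y)-\nu\varphi(y)/2}\,
   \overline{b^{(n)}(y,\bar z;1/\nu)},\qquad
 k_y(z)=K_N(z,\bar y)e^{-\nu\varphi(y)/2}.
\]
Let $f\in H^0(M,L^{\otimes N})$ have norm $1$, and set
$\tilde f(w)=f(z)e^{-\nu\Phi(z,\bar y)+\nu P(y)/2}$. Since
$P(z)+P(y)-2\Re\Phi(z,\bar y)=|w|^2+R(y,\bar y;w,\bar w)$, one has
\begin{equation}\label{eq:pair}
 \langle f,u-k_y\rangle=e^{\nu(P-\varphi)(y)/2}
 \Big(\frac{\nu^d}{\pi^d}\int\chi\tilde fQ^*e^{-\nu|w|^2}\dd w
   -\tilde f(0)\Big).
\end{equation}
The first factor is at most $e^n$. By Proposition \ref{prop:known} and
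\eqref{eq:taylor}, for $|w|\leq c_2$,
\begin{equation}\label{eq:ftilde}
 |\tilde f(w)|\leq C^nN^{d/2}e^{(1/2+2\delta)\nu|w|^2}.
\end{equation}
Let $p$ be the Taylor polynomial of $\tilde f$ of order $3n$. Cauchy's
inequality on $|w|=\varrho$ gives $|p|\leq C^nN^{d/2}(1+|w|/\varrho)^{3n}$.
As $\nu|w|^2=n|w|^2/\varrho^2$, it follows that $p$ satisfies
\eqref{eq:ftilde} on all of $\C^d$.

Since $q$ has degree at most $3n$, invariance under $w\mapsto e^{it}w$
gives $\int\chi(\tilde f-p)qe^{-\nu|w|^2}\dd w=0$. By Lemma \ref{lem:q},
$(\nu/\pi)^d\int pqe^{-\nu|w|^2}\dd w=\tilde f(0)$. The bracket in
\eqref{eq:pair} is thus equal to
\[
 \frac{\nu^d}{\pi^d}\int
 \big(\chi\tilde f(Q^*-q)-(1-\chi)pq\big)e^{-\nu|w|^2}\dd w.
\]
By \eqref{eq:Omega} and \eqref{eq:ftilde}, its modulus is at most
\[
 C^nN^{d/2}\nu^d\int(\varrho+|w|)^ne^{-\nu|w|^2/4}\dd w
 \leq N^{d/2}(C\varrho)^n.
\]
Taking the supremum over $f$, we obtain
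$\|S_Nu-k_y\|\leq N^{d/2}(C\varrho)^n$.

\step{Fourth step: pointwise bounds.}
One has $|u|_h\leq C^nN^de^{-\nu|w|^2/3}$, and $C^n$ can be replaced by $C$
when $y=0$. In the metric of $M$, $|\overline\partial\chi|\leq C/r$. Since
$N\geq1/c_0$ is large, Proposition \ref{prop:known} gives
\[
 \|u-S_Nu\|\leq C^nN^{d/2}e^{-c\nu}\leq N^{d/2}(C\varrho)^n.
\]
Hence $\|u-k_y\|\leq N^{d/2}(C\varrho)^n$. The section $u-k_y$ is
holomorphic for $|w|<c_2/2$, and $\nu^{-1/2}\leq c_2/8$. Proposition
\ref{prop:known} then gives
\begin{equation}\label{eq:point}
 |u-k_y|_h\leq N^d(C\varrho)^n\qquad\text{for }|w|\leq c_2/4.
\end{equation}
On a ball of radius $cN^{-1/2}$ around any other point of $M$, the $L^2$
norm of $u$ is at most $C^nN^{d/2}e^{-c\nu}$. Therefore
$|k_y|_h\leq N^d(C\varrho)^n$ at such a point.

\step{Fifth step: identification of the amplitude.}
Fix $n$, $A$ and $|v|\leq1$, take $z=y=v/\sqrt\nu$ in \eqref{eq:point}, and
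let $N\to\infty$. With \eqref{eq:taylor}, we find
\[
 \Pi_N(y)=\overline{b^{(n)}(y,\bar y;1/\nu)}+O(\nu^{-n/2}).
\]
Compare this with Proposition \ref{prop:known}, and separate the terms
according to their degrees in $\nu^{-1/2}$ and in $v$. This shows that
$b_j(y,\bar y)$ and the real function $r^{2j}a_j(y)$ have the same Taylor
polynomial of order $n-1-2j$. Hence
$\overline{b^{(n)}(y,\bar z;1/\nu)}=a^{(n)}(z,\bar y)$ for every $N$. All
the claims now follow from \eqref{eq:bn} and the fourth step when
$nA^2\leq c_0N$.

If $nA^2>c_0N$, then $\varrho\geq c$. For $y=0$, both $|S_N|$ and the
pointwise norm of the approximate kernel are then at most
$N^d(C\varrho)^n$, by Proposition \ref{prop:known} and \eqref{eq:bn}. This
proves the second point in the remaining case.
\end{proof}

\subsection{Smooth and Denjoy--Carleman metrics}

\begin{proof}[Proof of Theorem \ref{thr:exp}]
By Lemma \ref{lem:charts}, Proposition \ref{prop:local} applies at every
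point with $A=CA_n$. This gives the first two statements.

For the third, let $n=2j+m$. The polynomial $[\varphi]_{n+2}$, normalised
as in the first step with $r=c/A_n$, satisfies \eqref{eq:Phi}. By Lemma
\ref{lem:b}, its amplitude satisfies $|b_j|\leq(Cj)^j$ for
$|x|,|\eta|\leq\frac12$. The fifth step, applied with $n+1$ in place of
$n$, identifies the Taylor polynomials of order $m$ of $b_j$ and of
$r^{2j}a_j$ at a possibly smaller scale. Since the amplitude commutes with
dilations, the same identity holds at the scale $r$. Cauchy's inequality
gives $r^{2j+m}|\nabla^ma_j|\leq m!\,C^m(Cj)^j$ in the original chart.
\end{proof}

Let now $(\mathcal M_n)_{n\geq0}$ be a positive log-convex sequence with
$\mathcal M_0=1$ and $\mathcal M_n^{1/n}\to\infty$. Suppose that
\begin{equation}\label{eq:DC}
 |\nabla^{n+2}\varphi|\leq(n+2)!\,C^n\mathcal M_n\qquad(n\geq1),
\end{equation}
so that $A_n^n\leq C^n\mathcal M_n$. By Lemma \ref{lem:bern}, there is
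$C_*$ such that the term of degree $m+2\geq3$ in the holomorphic Taylor
series of $\varphi$ is at most $2^{-m}\mathcal M_m(C_*|z|)^m|z|^2$. We
define the diastasis, independently of $N$, by summation to the least term.
For $z\neq0$, let $m(z)$ be the largest minimiser of
$\mathcal M_m(C_*|z|)^m$, and set
\[
 \mathcal D(y+z,y)=\varphi(y+z)+\varphi(y)-2\Re T_{m(z)+2}\varphi(y,z),
 \qquad\mathcal D(y,y)=0.
\]
Finally, let $r_N>0$ be the solution of
$\inf_n\mathcal M_nr^n=e^{-Nr^2}$. Up to a bounded factor, this is the
radius $f(N)\sqrt{\log N/N}$ of \cite{HX1}, where the infimum is taken over
real $n$. The following is the formula of \cite[Conjecture 1.6]{HX1}, with
a constant in front of the radius as in \cite{XX}.

\begin{cor}\label{cor:DC}
Assume \eqref{eq:DC}. For $N$ large there is $n$ such that
$\mathcal R_{n,N}\leq N^de^{-cNr_N^2}$. Moreover, uniformly for $|y|\leq1$
and $|z|\leq cr_N$,
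\[
 |S_N(y+z,y)|=N^de^{-N\mathcal D(y+z,y)/2}\big(1+O(N^{-1})\big).
\]
\end{cor}

\begin{proof}
Write $r=r_N$ and $W=Nr^2$, and let $n_0$ attain the infimum. As
$N\to\infty$, one has $r\to0$ and $n_0\to\infty$. Also
$W/\log N\to\infty$, because $e^{-W}\leq\mathcal M_m(W/N)^{m/2}$ for each
$m$. For small $\epsilon>0$, let
$n=\min(n_0,\lfloor\epsilon^2W\rfloor)$ and $\rho=\epsilon r\geq\sqrt{n/N}$.
By log-convexity $\mathcal M_nr^n\leq1$, and $\mathcal M_nr^n=e^{-W}$ if
$n=n_0$. Hence, for any given $C$ and for $\epsilon\leq1/(eC)$,
\begin{equation}\label{eq:small}
 \mathcal M_n(C\rho)^n\leq e^{-n}\mathcal M_nr^n\leq e^{-cW}.
\end{equation}
This proves the first claim, and shows that Theorem \ref{thr:exp} applies
for $|z|\leq\rho$.

For such $z$ one has $m(z)\geq n$, and $\mathcal M_m(C_*|z|)^m$ is
non-increasing up to $m(z)$. Therefore
$|T_{m(z)+2}\varphi-T_{n+1}\varphi|\leq e^{-cW}$. Next, we group the terms
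of the amplitude with $j\geq1$ according to $p=2j+|\alpha|$, and use
$j!\,N^{-j}\leq N^{-1}\rho^{2j-2}$. By the third part of Theorem
\ref{thr:exp}, their sum is at most
\[
 \frac CN\sum_{p=2}^n2^{-p}\mathcal M_p(C\rho)^{p-2}
 \leq\frac CN\max(\mathcal M_2,Ne^{-cW})=O(N^{-1}),
\]
where we used log-convexity and \eqref{eq:small}. Finally
$\mathcal D=O(|z|^2)$. If $|z|/r$ is small enough, the remainder is thus at
most $e^{-cW/2}=O(N^{-1})$ times the main term.
\end{proof}

\subsection{A metric with one singular point}

\begin{proof}[Proof of Theorem \ref{thr:counter}]
A Kodaira embedding provides a real-analytic, positively curved metric
$h_0$ on $L$, as well as a real-analytic embedding $\iota$ of $M$ into a
Euclidean space. Fix $p\in M$ and set
\[
 q(x)=|\iota(x)-\iota(p)|^2,\qquad h=h_0\exp(-\epsilon e^{-1/q}).
\]
For small $\epsilon>0$, this metric is smooth and positively curved. It is
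not real-analytic, since $e^{-1/q}$ is flat at $p$ and positive elsewhere.

Let $y\neq p$ and $\lambda=\dist(y,p)$. On a complex ball of radius
$c\lambda$ around $y$, the holomorphic extension $\tilde q$ of $q$
satisfies $|\tilde q-q(y)|\leq q(y)/2$. On this ball,
$|e^{-1/\tilde q}|\leq e^{-c/\lambda^2}\leq C\lambda^2$. By Cauchy's
inequality, Proposition \ref{prop:local} applies at $y$ with $A=C/\lambda$,
for every $n$. Taking $n=\lfloor c'N\lambda^2\rfloor$ with $c'$ small, we
obtain
\[
 |S_N(x,y)|\leq CN^d\big(e^{-cN\dist(x,y)^2}+e^{-cN\dist(y,p)^2}\big).
\]
If $n=0$ or $y=p$, this follows from $|S_N|\leq CN^d$. Since $|S_N|$ is
symmetric, we may assume that $\dist(y,p)\geq\dist(x,p)$. Then
$\dist(y,p)\geq\dist(x,y)/2$, and the claim follows.
\end{proof}

\section{From the Bergman kernel to the metric}\label{sec:converse}

In this section we approximate the potential, along real lines, by linear
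combinations of the functions $N^{-1}\log K_N$. The main difficulty is to
show that these logarithms are holomorphic on large enough discs, without
any information on the high derivatives of the metric.

\subsection{Absence of zeros}

\begin{lem}\label{lem:zero}
For every $C_0\geq1$ there exist $\tau,c>0$ and $k_0$ with the following
property. Let $k\geq k_0$. Let $(F_\nu)_{\nu\geq1}$ be a sequence of
functions holomorphic near the closed unit disc, real on $[-1,1]$, with
$|F_\nu|\leq e^{C_0\nu}$. Let $\phi$ and
$\alpha_0=1,\alpha_1,\ldots,\alpha_{k-1}$ be real functions on $[-1,1]$ with
$|\phi(s)|\leq C_0s^2$ and $|\alpha_j|\leq j!\,\tau^j$. Suppose that, on
$[-1,1]$,
\begin{equation}\label{eq:hyp}
 \Big|e^{-\nu\phi}F_\nu-\sum_{j<l}\alpha_j\nu^{-j}\Big|
 \leq l!\,(\tau/\nu)^l\qquad(1\leq l\leq k,\ \nu\geq1).
\end{equation}
Then, for $k\leq\nu\leq2k$, the function $F_\nu$ has a holomorphic
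logarithm on $|s|\leq c$, which is real for real $s$ and satisfies
$|\log F_\nu|\leq\nu$.
\end{lem}

\begin{proof}
We assume that $\tau\leq1/(2C_0)$. In the first two steps, constants depend
on $C_0$ but not on $\tau$.

\step{First step: approximation of the Borel transform.}
For $l\geq1$, there are numbers $c_{l,\nu}$, $l\leq\nu\leq3l$, such that
\[
 \sum_\nu c_{l,\nu}\nu^m=\begin{cases}1&\text{if }m=1,\\
 0&\text{if }m\neq1,\ |m|\leq l,\end{cases}
 \qquad\sum_\nu|c_{l,\nu}|\leq C^l.
\]
Indeed, let $\mathcal L_\nu(X)$ be the Lagrange polynomials for these
$2l+1$ nodes, and let $c_{l,\nu}$ be the coefficient of $X^{l+1}$ in
$\nu^l\mathcal L_\nu$. The identities follow by interpolating $X^{l+m}$.
The bound follows from Cauchy's inequality, since
$|\mathcal L_\nu|\leq(4l)^{2l}/((\nu-l)!\,(3l-\nu)!)$ on $|X|=l$.

For $l\leq k$, set
\[
 G_l(s,t)=\sum_{\nu=l}^{3l}c_{l,\nu}e^{-\nu t}F_\nu(s),\qquad
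 J_l(s,u)=\sum_{j<l}\alpha_j(s)\frac{u^{j+1}}{(j+1)!}.
\]
The function $G_l$ is holomorphic and bounded by $C^l$ for $|s|,|t|\leq1$.
Let $s\in[-\tau,\tau]$, let $|t|\leq\tau$, and put $u=\phi(s)-t$, so that
$|u|\leq2\tau$. For $l\leq\nu\leq3l$, \eqref{eq:hyp} and Taylor's formula
for $e^{\nu u}$ give
\[
 e^{-\nu t}F_\nu(s)=\Big(\sum_{p\leq l}\frac{(\nu u)^p}{p!}\Big)
  \Big(\sum_{j<l}\alpha_j(s)\nu^{-j}\Big)+O\big((C\tau)^l\big).
\]
The product is a Laurent polynomial in $\nu$ with exponents in $[-l,l]$, in
which the coefficient of $\nu$ is $J_l(s,u)$. Therefore
\begin{equation}\label{eq:GJ}
 |G_l(s,t)-J_l(s,\phi(s)-t)|\leq(C\tau)^l
 \qquad(s\in[-\tau,\tau],\ |t|\leq\tau).
\end{equation}

\step{Second step: a bound independent of $k$.}
For $s$ and $t$ as in \eqref{eq:GJ}, we deduce that
\[
 |G_2+t|\leq C\tau^2,\qquad|G_{l+1}-G_l|\leq(C\tau)^l\quad(2\leq l<k).
\]
We apply the third part of Lemma \ref{lem:bern} with $\rho=\tau$, and with
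$m=2$ and $m=l$ respectively. It shows that the same bounds hold for
complex $|s|\leq\tau$, with a larger $C$. Summing them gives
$|G_k+t|\leq C\tau^2$ for small $\tau$. We now fix $\tau$ so that
$C_0\tau\leq1/100$, so that the right-hand side of \eqref{eq:GJ} is at most
$100^{-l}$, and so that
\begin{equation}\label{eq:Gk}
 |G_k(s,t)+t|\leq\tau/100\qquad(|s|,|t|\leq\tau).
\end{equation}

\step{Third step: holomorphic approximation of $\phi$ and $\alpha_j$.}
By Rouch\'e's theorem, $G_k(s,\cdot)$ has exactly one zero $\psi(s)$ in
$|t|<\tau$. The function $\psi$ is holomorphic for $|s|\leq\tau$, and
$|\psi|\leq\tau/100$. By \eqref{eq:Gk}, $|\partial_tG_k+1|\leq1/25$ for
$|t|\leq3\tau/4$. Since $J_k(s,0)=0$, it follows from \eqref{eq:GJ} that
\begin{equation}\label{eq:psi}
 |\psi-\phi|\leq2\cdot100^{-k}\qquad\text{on }[-\tau,\tau].
\end{equation}
Define holomorphic functions $\tilde\alpha_j$ by
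\[
 G_k(s,\psi(s)-u)=\sum_{j\geq0}\tilde\alpha_j(s)\frac{u^{j+1}}{(j+1)!},
 \qquad|u|\leq\tau/2.
\]
The left-hand side is within $\tau/50$ of $u$. For real $s$, it is within
$4\cdot100^{-k}$ of $J_k(s,u)$, by \eqref{eq:GJ} and \eqref{eq:psi}.

Let $l=\lfloor\tau k/4\rfloor$ and $k\leq\nu\leq2k$. For $1\leq j<l$ one
has $(j+1)!\,(2/(\tau\nu))^j\leq2^{-j}$. Cauchy's inequality in $u$ thus
gives
\[
 |\tilde\alpha_j|\nu^{-j}\leq\frac{2^{-j}}{25}\quad\text{for }|s|\leq\tau,
 \qquad
 |\tilde\alpha_j-\alpha_j|\nu^{-j}\leq\frac8\tau2^{-j}100^{-k}
 \quad\text{on }[-\tau,\tau].
\]

\step{Fourth step: conclusion.}
Let $\tilde a=1+\sum_{1\leq j<l}\tilde\alpha_j\nu^{-j}$ and
$H=e^{-\nu\psi}F_\nu-\tilde a$. On $|s|\leq\tau$, one has
$|\tilde a-1|\leq1/25$ and $|H|\leq e^{Ck}$. On $[-\tau,\tau]$,
\eqref{eq:hyp} and the third step give
\[
 |H|\leq C(k\,100^{-k}+\tau^l)\leq e^{-c'k}
\]
if $k$ is large. We apply the third part of Lemma \ref{lem:bern} to
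$H(\tau s)$, with $\rho=\frac12$ and with $m$ a large multiple of $k$. It
gives $|H(s)|\leq2e^{Ck|s|-c'k}\leq\frac14$ for $|s|\leq c$ and
$k\geq k_0$. On this disc, $\nu\psi+\operatorname{Log}(\tilde a+H)$ is a
logarithm of $F_\nu$ bounded by $\nu$. For real $s$, its imaginary part
belongs to $\pi\mathbb Z$ and has modulus less than $1$ by \eqref{eq:psi},
so it vanishes.
\end{proof}

\subsection{Extrapolation of Bergman potentials}

Fix a chart, a point $|y|\leq1$ and a unit vector $v\in\C^d$. All estimates
below are uniform in these choices. Let $f(s)=\varphi(y+sv)$ for real $s$,
and let $f_m$ be its Taylor polynomial of order $m$ at $0$. The function
\[
 \mathcal K_N(s)=N^{-d}K_N\big(y+sv,\overline{y+\bar sv}\big)
\]
is holomorphic for $|s|\leq1$, and equals $e^{Nf(s)}\Pi_N(y+sv)$ for real
$s$. For $0\leq\gamma\leq1$, consider the condition
\begin{equation}\label{eq:H}
 |\mathcal K_N(s)e^{-Nf_2(s)}|\leq Ce^{CN|s|^{2+\gamma}}
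 \qquad(|s|\leq1,\ N\geq1).
\end{equation}
With $\beta=\sum\varphi_{j\bar k}(y)v_j\bar v_k$, Taylor's formula gives
\begin{align*}
 \tfrac12\big(\varphi(y+sv)+\varphi(y+\bar sv)\big)
   &=\Re f_2(s)+2\beta(\Im s)^2+O(|s|^3),\\
 \tfrac12\dist(y+sv,y+\bar sv)^2&=2\beta(\Im s)^2+O(|s|^3).
\end{align*}
Hence \eqref{eq:H} always holds with $\gamma=0$, because $|S_N|\leq CN^d$.
Under property (iii) of Theorem \ref{thr:anal}, it holds with the exponent
$\gamma>0$ given there.

For $k\leq\nu\leq2k$, let $c'_\nu=\prod_{\nu'\neq\nu}\nu/(\nu-\nu')$, where
$\nu'$ runs from $k$ to $2k$. By Lagrange interpolation, for every
polynomial $P$ of degree at most $k$,
\begin{equation}\label{eq:rich}
 \sum_\nu c'_\nu P(1/\nu)=P(0),\qquad\text{and}\qquad
 \sum_\nu|c'_\nu|\leq\frac{(4k)^k}{k!}\leq(4e)^k.
\end{equation}
These are the weights of Richardson extrapolation. We call $\sigma$
\emph{dyadic} if $\sigma=2^{-i}$ for some integer $i\geq0$.

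\begin{prop}\label{prop:extra}
Assume \eqref{eq:H}. There exist $k_0,C,c_3>0$ with the following property.
Let $k\geq k_0$, let $\sigma\leq c_3/B_k$ be dyadic, and set
$\ell=\sigma^{2/(2+\gamma)}$. Then
\[
 U_\sigma=\sum_{\nu=k}^{2k}c'_\nu\,\frac{\sigma^2}{\nu}
   \log\mathcal K_{\nu/\sigma^2},
\]
with logarithms real on the real axis, is holomorphic on $|s|\leq c_3\ell$.
It satisfies $|U_\sigma-f_2|\leq C^k\sigma^2$ on this disc, and
$|U_\sigma-f|\leq\sigma^2(C\sigma B_k)^{2k}$ on its real diameter.
\end{prop}

\begin{proof}
With $N=\nu/\sigma^2$, set
\[
 F_\nu(s)=\mathcal K_N(\ell s)e^{-Nf_2(\ell s)},\qquad
 \phi(s)=\frac{(f-f_2)(\ell s)}{\sigma^2},\qquad
 \alpha_j(s)=\sigma^{2j}a_j(y+\ell sv).
\]
One has $\ell^3\leq\ell^{2+\gamma}=\sigma^2$, and
$|a_j|\leq E_j\leq j!\,B_k^{2j}$ for $1\leq j\leq k$. Lemma \ref{lem:zero}
therefore applies, with a fixed $C_0$, as soon as $\sigma^2B_k^2\leq\tau$.
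Together with \eqref{eq:rich}, it gives the holomorphy of $U_\sigma$ and
the first bound.

The polynomial $\sum_{j<k}a_j\hbar^j$ is within $\frac12$ of $1$ for
complex $|\hbar|\leq1/(3kB_k^2)$, so its logarithm is bounded by $1$ there.
For $\hbar=1/N\leq\sigma^2/k$, it follows that $\log\Pi_N$ is within
$(C\sigma B_k)^{2k}$ of a polynomial in $\hbar$ of degree less than $k$,
with coefficients independent of $N$. For real $s$, the quantity
$\hbar\log\mathcal K_N(s)$ is thus within $\sigma^2(C\sigma B_k)^{2k}$ of a
polynomial in $\hbar$ of degree at most $k$ with constant term $f(s)$. We
conclude by \eqref{eq:rich}.
\end{proof}

\subsection{Optimality of the remainder}

\begin{proof}[Proof of Theorem \ref{thr:sharp}]
Theorem \ref{thr:exp} with $n=2k$ and $z=0$ gives
$E_k\leq k!\,(CA_{2k})^{2k}$, hence the upper bound. For the lower bound,
let $n\geq4$ and write
\[
 k=\lceil(n+1)/2\rceil,\qquad p=n+2,\qquad A=A_n,\qquad B=B_k.
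\]
We will find $n_0\geq4$ and $\Gamma$ such that
\begin{equation}\label{eq:claim}
 n\geq n_0\ \text{ and }\ A\geq\Gamma^2B\quad\Longrightarrow\quad
 \frac{|f^{(p)}(0)|}{p!}\leq\frac{A^n}2\ \text{ for all charts, $y$ and $v$.}
\end{equation}
This suffices. Indeed, given $K$, let $n$ be the least index such that
$A_n=A_{2K-1}$. If $n<n_0$, then $A_{2K-1}\leq A_{n_0}B_K$. Otherwise
$A_n^n$ is the supremum of $|f^{(p)}(0)|/p!$, and \eqref{eq:claim} forces
$A_n<\Gamma^2B_k\leq\Gamma^2B_K$.

Assume that $A\geq\Gamma^2B$, where $\Gamma\geq2$ is a power of $2$. We use
Proposition \ref{prop:extra} with $\gamma=0$, and take $n_0\geq2k_0$. The
constants below do not depend on $\Gamma$.

\step{First step: small scales.}
Let $c_4,c_5\leq c_3$ be small constants. Let $\sigma\leq c_4/A$ be dyadic
and let $N=\nu/\sigma^2$ with $k\leq\nu\leq2k$. Then
$\sigma^2/2\leq n/N\leq2\sigma^2$. We apply Proposition \ref{prop:local},
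centred at $y$, to the points $y+sv$ and $y+\bar sv$. For complex
$|s|\leq c_5\sigma$, it gives
\[
 \mathcal K_N(s)=e^{Nf_{n+1}(s)}
 \big(a^{(n)}(sv,s\bar v)+O((C\sigma A)^n)\big),
\]
because the weight in \eqref{eq:local} differs from $|e^{Nf_{n+1}(s)}|$ by a
factor at most $e^{CN|s|^2}\leq C^n$.

The function $\operatorname{Log}a^{(n)}(sv,s\bar v)$ is holomorphic and
bounded by $1$ on $|s|\leq c/A$. On $|s|\leq c_5\sigma$, it is therefore
within $(C\sigma A)^n$ of its Taylor polynomial of order $n-1$. By
\eqref{eq:rich}, $U_\sigma$ is within $\sigma^2(C\sigma A)^n$ of a
polynomial of degree at most $n+1$ on the complex disc $|s|\leq c_5\sigma$.
Consequently, for $m\geq n+1$, the Taylor polynomial of $U_\sigma$ of order
$m$ approximates $f$ on $[-c_5\sigma/2,c_5\sigma/2]$ with an error at most
\begin{equation}\label{eq:err}
 \sigma^2\big(2^{-m}(C\sigma A)^n+(C\sigma B)^{2k}\big).
\end{equation}

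\step{Second step: the initial scale.}
Let $\sigma_0$ be dyadic with $c_4/2<\sigma_0A\leq c_4$. Set
$\sigma_i=2^{-i}\sigma_0$ and $\rho_i=c_5\sigma_i/2$. Since
$\Gamma\sigma_0B\leq c_4/\Gamma$, Proposition \ref{prop:extra} applies with
$\sigma=\Gamma\sigma_0$. Let $P_0$ be the Taylor polynomial of
$U_{\Gamma\sigma_0}$ of order $n+1$. On $[-\rho_0,\rho_0]$,
\[
 |f-P_0|\leq\Gamma^2\sigma_0^2\big(C^k\Gamma^{-n-2}+(C/\Gamma)^{2k}\big)
 \leq\sigma_0^2C^n\Gamma^{-n/2}=:\eps_0.
\]

\step{Third step: summation.}
Let $\kappa\geq2$ be an integer. For $i\geq1$, let $m_i=\kappa p+i$, let
$P_i$ be the Taylor polynomial of $U_{\sigma_i}$ of order $m_i$, and let
$\eps_i$ be the corresponding error \eqref{eq:err}. Since
$2k-n\in\{1,2\}$ and $B\leq A/\Gamma^2$, one has
\[
 \eps_i\sigma_i^{-p}\leq2^{-i}(CA)^n\big(2^{-\kappa n}+\Gamma^{-n/2}\big)
 \qquad(i\geq0).
\]
Moreover $(m_i/p)^p\leq\kappa^pe^{i/2}$, and $e^{1/2}<2$. Lemma
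\ref{lem:sum} gives
\[
 \frac{|f^{(p)}(0)|}{p!}\leq
 (C\kappa^2A)^n\big(2^{-\kappa n}+\Gamma^{-n/2}\big),
\]
with $C$ independent of $\kappa$ and $\Gamma$. We choose $\kappa$ such that
$C\kappa^22^{-\kappa}\leq\frac14$, and then $\Gamma$ such that
$C\kappa^2\Gamma^{-1/2}\leq\frac14$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Characterisation of real-analytic metrics}

Under the sharp Gaussian bound, the discs in Proposition \ref{prop:extra}
have a radius much larger than $\sigma$. This gain lets us bound $A_n$ by a
power of itself smaller than one.

\begin{proof}[Proof of Theorem \ref{thr:anal}]\leavevmode
\step{(i) is equivalent to (ii).}
By Theorem \ref{thr:sharp}, (i) holds if and only if $B_k$ is bounded. If
$B_k^2\leq R$ for all $k$, then (ii) follows with $c=1/(3R)$ from
$E_k\leq R^kk!$, applied with $k=\lfloor cN\rfloor+1$.

Conversely, assume (ii). The $k$-th remainder is at most
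$Ce^{-c'N}\leq Ck!\,(c'N)^{-k}$, plus the sum of the terms $CR^jj!\,N^{-j}$
over $k\leq j\leq cN$ or over $cN<j<k$. In the first range, the ratio of
two consecutive terms is at most $cR<1$. In the second,
$j!\,N^{-j}\leq c^{j-k}k!\,N^{-k}$. Hence $E_k\leq C^kk!$, and $B_k$ is
bounded.

\step{(i) implies (iii).}
We may assume that $N$ is large. Apply Proposition \ref{prop:local} with
$n$ a small multiple of $N$. For $x=y+z$ near $y$, one has, uniformly in
$n$,
\[
 \Re T_{n+1}\varphi(y,z)-\tfrac12(\varphi(x)+\varphi(y))
 =-\tfrac12\dist(x,y)^2+O(\dist(x,y)^3).
\]
The remainder $N^de^{-cN}$ is smaller than $N^de^{-N\dist(x,y)^2/2}$ near
the diagonal, so (iii) holds there with $\gamma=1$. Away from the diagonal,
the exponent in (iii) is non-negative if $C$ is large.

\step{(iii) implies (i).}
We use Proposition \ref{prop:extra} with $\gamma>0$. Let
$k\geq\max(k_0,6/\gamma)$ and $p\in\{2k+1,2k+2\}$. Let $\sigma_0$ be dyadic
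with $c_3/2<\sigma_0B_k\leq c_3$, and set
\[
 \sigma_i=2^{-i}\sigma_0,\qquad\ell_i=\sigma_i^{2/(2+\gamma)},\qquad
 \rho_i=c_3\ell_i/2,\qquad m_i=pi.
\]
Let $P_0=f_2$ and, for $i\geq1$, let $P_i$ be the Taylor polynomial of
$U_{\sigma_i}$ of order $m_i$. On $[-\rho_0,\rho_0]$, one has
$|f-P_0|\leq C\ell_0^3\leq C\sigma_0^2$. For $i\geq1$, on
$[-\rho_i,\rho_i]$,
\[
 |f-P_i|\leq C^k\sigma_i^22^{-pi}+\sigma_i^2(C\sigma_iB_k)^{2k}
 \leq C^k\sigma_0^24^{-ki}.
\]
Moreover $\ell_i^{-p}=\ell_0^{-p}4^{ip/(2+\gamma)}$ and
$k-p/(2+\gamma)\geq p\gamma/6-1\geq p\gamma/12$. Lemma \ref{lem:sum} gives
\[
 \frac{|f^{(p)}(0)|}{p!}\leq\sigma_0^2\Big(\frac C{\ell_0}\Big)^p
 \sum_{i\geq1}\big(i\,4^{-\gamma i/12}\big)^p
 \leq\Big(\frac{C'}{\ell_0}\Big)^{p-2},
\]
since $\sigma_0\leq\ell_0$. Here $\ell_0^{-1}\leq CB_k^{2/(2+\gamma)}$.
This covers all orders $p$ except finitely many, and $B_k$ is
non-decreasing. Using the upper bound in Theorem \ref{thr:sharp}, we obtain
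for every $k$
\[
 A_{2k}\leq CB_k^{2/(2+\gamma)}\leq C'A_{2k}^{2/(2+\gamma)}.
\]
As $A_{2k}$ is finite and $\gamma>0$, the sequence $(A_n)$ is bounded.
Hence $h$ is real-analytic.
\end{proof}

\end{document}
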